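\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fA}{\mathfrak{A}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Sharp transversality in multilinear restriction]{Multilinear restriction with sharp dependence on the transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the constant in the Bennett--Carbery--Tao multilinear restriction theorem can be taken to be $C_\varepsilon R^\varepsilon\nu^{-1/2}$, where $\nu$ is the transversality parameter. The power of $\nu$ is optimal. This was known for the paraboloid in $\R^3$, by work of Ramos; our result holds in every dimension and needs no curvature. We also prove an affine-invariant estimate, weighted by the determinant of the normals, whenever this determinant does not change sign. For $n\ge5$ the weighted estimate is false without the sign condition.
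\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $n\ge2$ and $I:=[-1,1]^{n-1}$. To a smooth map $\Sigma\colon I\to\R^n$ we attach the \textit{extension operator}
\[
E_\Sigma f(x):=\int_I e^{ix\cdot\Sigma(u)}f(u)\,\ud u,\qquad x\in\R^n,
\]
and the \textit{normal field} $X_\Sigma\colon I\to\R^n$, defined by
\[
X_\Sigma(u)\cdot y=\det\big(\partial_1\Sigma(u),\dots,\partial_{n-1}\Sigma(u),y\big),\qquad y\in\R^n.
\]
For $U\subseteq I$, elements of $L^2(U)$ are understood to vanish outside $U$. Throughout, $q:=\frac2{n-1}$ and $Q_R:=[-R,R]^n$.

\begin{definition}
A \textit{system} $(\Sigma_j,U_j)_{j=1}^n$ consists of smooth maps $\Sigma_j\colon I\to\R^n$ and measurable sets $U_j\subseteq I$. Write $E_j:=E_{\Sigma_j}$, $X_j:=X_{\Sigma_j}$ and
\[
\Delta(\bu):=\det\big(X_1(u_1),\dots,X_n(u_n)\big),\qquad \bu=(u_1,\dots,u_n).
\]
For $\nu\ge0$, the system is \textit{$\nu$-transverse} if $\Delta\ge\nu$ on $U_1\times\dots\times U_n$.
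\end{definition}

This is the transversality hypothesis of \cite{BCT}. If the $U_j$ are connected, then it is equivalent to $|\Delta|\ge\nu$ for $\nu>0$, after possibly reflecting one parametrisation. The basic estimate for such systems is the following.

\begin{theorem}[Bennett--Carbery--Tao \cite{BCT}]
Consider a $\nu$-transverse system of parametrised hypersurfaces, with $\nu>0$. For each $\varepsilon>0$ there is a constant $C$, depending on $\varepsilon$, $\nu$ and the hypersurfaces, such that
\begin{equation}\label{eq:BCT}
\Big\|\prod_{j=1}^nE_jf_j\Big\|_{L^q(Q_R)}\le CR^\varepsilon\prod_{j=1}^n\|f_j\|_2
\end{equation}
for all $R\ge1$ and $f_j\in L^2(U_j)$.
\end{theorem}

Our subject is the dependence of $C$ on $\nu$. When the $\Sigma_j$ are linear, \eqref{eq:BCT} is the Loomis--Whitney inequality in skew coordinates, with constant a multiple of $\nu^{-1/2}$. The multilinear Kakeya inequality is also known with its sharp dependence on the transversality \cite{Guth1,BG,CV}. However, the deduction of \eqref{eq:BCT} uses the Kakeya inequality at every stage of an induction on scales, and pays a power of $\nu$ each time. Ramos avoided this loss in one case.

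\begin{theorem}[Ramos \cite{Ramos1}]\label{thm:Ramos}
Let $n=3$ and $\Sigma_j(u)=(u,|u|^2)$, and suppose $|\Delta|\ge\nu$ on $U_1\times U_2\times U_3$. Then \eqref{eq:BCT} holds with $C=C_\varepsilon\nu^{-1/2}$.
\end{theorem}

To our knowledge, the corresponding question has remained open for $n\ge4$, and for general surfaces when $n=3$. We mention three related developments.
\begin{itemize}
\item Tao \cite{Tao} removed the factor $R^\varepsilon$ for exponents greater than $q$. His constant is polynomial in $1/\nu$, with an unspecified exponent.
\item Ramos \cite{Ramos2} obtained further refinements for small transversality, again in $\R^3$.
\item Temur \cite{Temur} recently proved endpoint $k$-linear estimates for curved hypersurfaces when $k<n$, with the transversality held fixed.
\end{itemize}

\subsection{Affine invariance}
For $A\in\mathrm{GL}(n,\R)$ we have
\begin{equation}\label{eq:affine}
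E_{A\Sigma}f(x)=E_\Sigma f(A^\top x)\qquad\text{and}\qquad X_{A\Sigma}=(\det A)A^{-\top}X_\Sigma.
\end{equation}
Replacing every $\Sigma_j$ by $A\Sigma_j$ therefore multiplies $|\Delta|$ by $|\det A|^{n-1}$. It multiplies the $L^q$ norm of $\prod_jE_jf_j$, over corresponding domains, by $|\det A|^{-(n-1)/2}$. So $\nu^{-1/2}$ is the power compatible with affine invariance. One may also build this power into the operator, by setting
\[
T(f_1,\dots,f_n)(x):=\int_{I^n}e^{ix\cdot(\Sigma_1(u_1)+\dots+\Sigma_n(u_n))}|\Delta(\bu)|^{1/2}\prod_{j=1}^nf_j(u_j)\,\ud\bu.
\]
Affine-invariant formulations of this kind are discussed in \cite{Bennett,BI}.

\subsection{Main results}
In the next two theorems, $C_\varepsilon$ depends only on $n$, $\varepsilon$ and an upper bound for the $C^{N+1}$ norms of the $\Sigma_j$, where $N=N(n,\varepsilon)$. It does not depend on $\nu$ or on the sets $U_j$.

\begin{theorem}\label{thm:main}
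Let $n\ge2$ and $\nu>0$, and let $(\Sigma_j,U_j)_{j=1}^n$ be $\nu$-transverse. For all $\varepsilon>0$, $R\ge1$ and $f_j\in L^2(U_j)$,
\[
\Big\|\prod_{j=1}^nE_jf_j\Big\|_{L^q(Q_R)}\le C_\varepsilon R^\varepsilon\nu^{-1/2}\prod_{j=1}^n\|f_j\|_2.
\]
\end{theorem}

In the weighted version the determinant is allowed to vanish.

\begin{theorem}\label{thm:weighted}
Let $n\ge2$ and let $(\Sigma_j,U_j)_{j=1}^n$ be $0$-transverse. For all $\varepsilon>0$, $R\ge1$ and $f_j\in L^2(U_j)$,
\[
\|T(f_1,\dots,f_n)\|_{L^q(Q_R)}\le C_\varepsilon R^\varepsilon\prod_{j=1}^n\|f_j\|_2.
\]
\end{theorem}

For polynomial maps the constants are uniform.

\begin{corollary}\label{cor:poly}
Suppose the $\Sigma_j$ are polynomials of degree at most $d$. Let $R\ge1$ and let $\Omega\subset\R^n$ be a convex body with $|x\cdot(\Sigma_j(u)-\Sigma_j(0))|\le R$ for all $x\in\Omega$, $u\in I$ and $j$. Then both theorems hold with $\Omega$ in place of $Q_R$, and with $C_\varepsilon$ depending only on $n$, $d$ and $\varepsilon$.
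\end{corollary}

The following examples are verified in the appendix.

\begin{proposition}\label{prop:examples}\leavevmode
\begin{enumerate}[a)]
\item Let $u_j$ be an interior point of $U_j$ for each $j$, with $\nu_0:=\Delta(\bu)>0$. For all large $R$ there are non-zero $f_j\in L^2(U_j)$ with
\[
\Big\|\prod_jE_jf_j\Big\|_{L^q(Q_R)}\ge c\,\nu_0^{-1/2}\prod_j\|f_j\|_2,
\]
where $c>0$ depends only on $n$ and the $C^2$ norms of the $\Sigma_j$.
\item If $n\ge5$, then there are quadratic maps $\Sigma_j$ and smooth functions $f_j$ on $I$ with $\|T(f_1,\dots,f_n)\|_{L^q(Q_R)}\ge cR^{(n-4)/2}$ for some $c>0$ and all large $R$.
\end{enumerate}
\end{proposition}

\begin{remark}
We comment on the scope of these results.\medskip

\noindent a) For the paraboloid, $|\Delta(\bu)|$ is a constant multiple of the volume of the simplex with vertices $u_1,\dots,u_n$. Thus Theorem~\ref{thm:main} bounds a product of $n$ free Schr\"odinger waves on $\R^{n-1}$, with connected frequency supports $U_j$, in terms of the least volume of a simplex with one vertex in each $U_j$. The $U_j$ may have unit size however small this volume is.\medskip

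\noindent b) By Proposition~\ref{prop:examples} a), the factor $\nu^{-1/2}$ is optimal for each individual system with open $U_j$ and $\nu=\inf\Delta$, not merely for the worst one. By part b), the sign condition in Theorem~\ref{thm:weighted} cannot be dropped when $n\ge5$.\medskip

\noindent c) Theorem~\ref{thm:main} extends to the hypothesis $|\Delta|\ge\nu$ if each $U_j$ has boundedly many components, by treating the components separately. It does not cover arbitrary disconnected sets on which $\Delta$ takes both signs. In that one respect Theorem~\ref{thm:Ramos}, as stated, is more general.\medskip

\noindent d) We do not remove the factor $R^\varepsilon$, and the number of derivatives that we use grows as $\varepsilon\to0$.
\end{remark}

\subsection{Proof sketch}
One would like to change coordinates so that the $j$th normal field points nearly along $e_j$, apply \eqref{eq:BCT}, and change back using \eqref{eq:affine}. There are two obstacles.

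First, no single change of coordinates will do, and the obvious remedy of cutting each $U_j$ into pieces of diameter $\nu$ costs a power of $\nu$. We show in \S\ref{sec:geometry} that far fewer pieces suffice. The hyperplanes spanned by $n-1$ of the normals generate a polyhedral cone with at most $2^{n-1}$ edges. Consequently, polylogarithmically many pieces make $\Delta$ almost constant, and this in turn is enough to find the required coordinates.

Secondly, the new hypersurfaces have $C^2$ norms as large as a power of $1/\nu$, so the known theorems would again lose such a power. We therefore use no second derivatives after the change of coordinates. Taylor approximation and a semialgebraic decomposition reduce matters to graphs with a small Lipschitz constant (\S\ref{sec:prelim}). For these we run an induction on scales which involves the Lipschitz constant alone (\S\ref{sec:recursion}). The induction follows the pattern of the short proofs of Guth \cite{Guth2} and Bejenaru \cite{Bejenaru}.

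\subsection{Notational conventions}
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $n$; other dependence is shown by subscripts or stated explicitly. The map $\pi_j\colon\R^n\to\R^{n-1}$ deletes the $j$th coordinate. With $q_0:=\min\{q,1\}$ we have
\begin{equation}\label{eq:triangle}
\Big\|\sum_iF_i\Big\|_q^{q_0}\le\sum_i\|F_i\|_q^{q_0}.
\end{equation}
In particular, a sum of $m$ terms has $L^q$ norm at most $m^n$ times that of its largest term.

\section{Geometry of transverse families}\label{sec:geometry}

\subsection{Extreme hyperplanes}
The first lemma is a variant of classical facts about common tangents to separated convex bodies \cite{Bisztriczky,CGPPSW}. We give a direct proof.

\begin{lemma}\label{lem:extreme}
Let $C_1,\dots,C_n\subset\R^n$ be non-empty compact convex sets with $\det>0$ on $C_1\times\dots\times C_n$. For each $j$ there are at most $2^{n-1}$ linear functionals $\ell_{j,i}$, positive on $C_j$, with the following property. For any choice of $v_m\in C_m$, $m\ne j$, the functional $v_j\mapsto\det(v_1,\dots,v_n)$ is a non-negative linear combination of the $\ell_{j,i}$.
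\end{lemma}

\begin{proof}
To simplify notation, take $j=n$. Fix $w\in C_n$ and define
\[
\ell_{\bv}:=\frac{\det(\bv,\,\cdot\,)}{\det(\bv,w)},\qquad \bv=(v_1,\dots,v_{n-1})\in C_1\times\dots\times C_{n-1}.
\]
These functionals are positive on $C_n$ and form a compact set. The extreme points of its convex hull are among the $\ell_{\bv}$, and it suffices to show that there are at most $2^{n-1}$ of them.

We first claim that an extreme point $\ell=\ell_{\bv}$ cannot take both signs on $C_m$, for any $m<n$. Suppose $\ell(v_m^+)>0>\ell(v_m^-)$ with $v_m^\pm\in C_m$. Let $\bv^\pm$ be obtained from $\bv$ by replacing $v_m$ with $v_m^\pm$, and put $\ell^\pm:=\ell_{\bv^\pm}$. Since $(\bv,w)$ is a basis, the functionals which equal $1$ at $w$ and vanish at $v_i$ for all $i<n$, $i\ne m$, form a line, parametrised by their value at $v_m$. This line contains $\ell$, $\ell^+$ and $\ell^-$. We have $\ell(v_m)=0$ and, interchanging two columns,
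\[
\ell^\pm(v_m)=-\ell(v_m^\pm)\frac{\det(\bv,w)}{\det(\bv^\pm,w)}.
\]
These two values have opposite signs. Hence $\ell$ lies strictly between $\ell^+$ and $\ell^-$, a contradiction.

Each extreme point $\ell$ therefore has a sign pattern $\sigma\in\{-1,1\}^{n-1}$ with $\sigma_m\ell\ge0$ on $C_m$ for all $m<n$. Suppose $\ell_{\bv}$ and $\ell_{\bv'}$ have the same pattern, and let $h:=\ell_{\bv}-\ell_{\bv'}$. Then $\sigma_mh(v_m)\le0\le\sigma_mh(v_m')$, so by convexity $h$ vanishes at some $v_m''\in C_m$. It also vanishes at $w$. Since $(v_1'',\dots,v_{n-1}'',w)$ is a basis, $h=0$. Thus each pattern occurs at most once.
\end{proof}

\subsection{Freezing the determinant}

\begin{proposition}\label{prop:freeze}
Let $A\ge1$ and $0<\delta,\tau<1/2$. Suppose $V_1,\dots,V_n\subseteq\{v\in\R^n:|v|\le A\}$ and $\det\ge0$ on $V_1\times\dots\times V_n$. Then each $V_j$ can be partitioned into $O_{A,\delta}\big((\log1/\tau)^{2^{n-1}}\big)$ relatively Borel parts, so that every product $V_1'\times\dots\times V_n'$ of parts has one of the following properties.
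\begin{enumerate}[i)]
\item We have $\det\le\tau$ on the product.
\item The product contains a tuple $\bw$ with $\det\bw>\tau$, and $|\det\bv-\det\bw|\le\delta\det\bw$ for all $\bv$ in the product.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\det(a_1,\dots,a_n)>0$ for some $a_j\in V_j$. Let $t:=c\delta\tau$, where $c>0$ is small depending on $n$ and $A$. For $v\in V_j$ put $v^t:=(1-t)v+ta_j$, and let $C_j$ be the closed convex hull of these vectors. By multilinearity,
\[
\det\ge t^n\det(a_1,\dots,a_n)>0\quad\text{on }C_1\times\dots\times C_n.
\]
Moreover, $|\det\bv^t-\det\bv|\lesssim_At$, where $\bv^t:=(v_1^t,\dots,v_n^t)$.

Take the functionals of Lemma~\ref{lem:extreme}, normalised so that $\max_{C_j}\ell_{j,i}=1$. For fixed vectors in the $C_m$, $m\neq j$, the determinant equals $\sum_i\alpha_i\ell_{j,i}$ with $\alpha_i\ge0$. Evaluating at a point where $\ell_{j,i}=1$ shows that $\alpha_i\le A^n$, so $\sum_i\alpha_i\le\beta:=2^{n-1}A^n$.

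Let $\kappa:=\delta/(4n)$. Partition $V_j$ according to the integer parts of the numbers
\[
\kappa^{-1}\log\big(\ell_{j,i}(v^t)+t\big).
\]
Since $0<\ell_{j,i}(v^t)\le1$, the number of parts is as claimed. Suppose $\bv$ and $\bw$ differ only in the $j$th entry, and $v_j$, $w_j$ lie in the same part. Then $\ell_{j,i}(v_j^t)\le e^\kappa\ell_{j,i}(w_j^t)+(e^\kappa-1)t$ for all $i$, and hence
\[
\det\bv^t+\beta t\le e^\kappa(\det\bw^t+\beta t).
\]
Changing one entry at a time, we obtain the same bound with $e^{n\kappa}$ in place of $e^\kappa$ for any $\bv$ and $\bw$ in a product of parts. By symmetry, and since $e^{n\kappa}-1\le\delta/2$,
\[
|\det\bv-\det\bw|\le\tfrac\delta2\det\bw+O_A(t).
\]
If i) fails, choose $\bw$ with $\det\bw>\tau$. Then ii) follows, provided $c$ is small enough.
\end{proof}

\subsection{Choosing coordinates}
Let $Y$ be a real $n\times n$ matrix. A \textit{cycle} is a list $i_1,\dots,i_m$ of $m\ge1$ distinct indices, and its \textit{weight} is $|Y_{i_1i_2}Y_{i_2i_3}\cdots Y_{i_mi_1}|^{1/m}$. Let $\mu(Y)$ be the largest weight of a cycle. Both $\mu(Y)$ and the principal minors of $Y$ are invariant under conjugation by diagonal matrices. Part a) of the next lemma is classical \cite{FP}; for the algebraic counterpart of part b), see \cite{LS}.

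\begin{lemma}\label{lem:matrix}\leavevmode
\begin{enumerate}[a)]
\item If $\gamma>0$ and $\mu(Y)\le\gamma$, then there are $d_1,\dots,d_n$ such that
\[
|Y_{il}|\,d_l\le\gamma d_i\quad\text{and}\quad1\le d_i\le\max\big\{1,\gamma^{-1}\max_{a,b}|Y_{ab}|\big\}^{n-1}\quad\text{for all }i,l.
\]
\item If all non-empty principal minors of $Y$ have modulus at most $\sigma\le1$, then $\mu(Y)\lesssim\sigma^{1/n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $d_i$ be the supremum of $\prod_{l=1}^m\gamma^{-1}|Y_{i_{l-1}i_l}|$ over all sequences $i=i_0,i_1,\dots,i_m$ with $m\ge0$. Deleting a cycle from a sequence does not decrease the product, so it is enough to consider $m\le n-1$. This gives the bounds for $d_i$. Placing $i$ in front of a sequence which starts at $l$ gives $\gamma^{-1}|Y_{il}|d_l\le d_i$.

b) Let $\mathcal Z$ be the compact set of matrices $Z$ with $\mu(Z)=1$ and all entries of modulus at most $1$. Given $Z\in\mathcal Z$, take a shortest cycle of non-zero weight. Any further non-zero entry $Z_{il}$, with $i$ and $l$ on this cycle, would produce a shorter one. The corresponding principal minor thus has exactly one non-zero term. By compactness, there is $0<c_n\le1$ such that every $Z\in\mathcal Z$ has a non-empty principal minor of modulus at least $c_n$.

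If $\mu:=\mu(Y)>0$, then by a) the matrix $\mu^{-1}Y$ is diagonally conjugate to an element of $\mathcal Z$. Hence $c_n\mu^m\le\sigma$ for some $1\le m\le n$, and so $\mu\le c_n^{-1}\sigma^{1/n}$.
\end{proof}

\begin{proposition}\label{prop:coords}
For each $0<\gamma<1$ there is $\delta=\delta(n,\gamma)\in(0,1/2)$ with the following property. If $V_1'\times\dots\times V_n'$ satisfies ii) in Proposition~\ref{prop:freeze}, then there are $B\in\mathrm{GL}(n,\R)$ and $d_1,\dots,d_n\ge1$ such that
\begin{equation}\label{eq:coords}
|d_jBv-e_j|\le\gamma\quad\text{for all }v\in V_j',\qquad \det B\prod_{j=1}^nd_j=\frac1{\det\bw},
\end{equation}
and
\begin{equation}\label{eq:size}
\|B\|\lesssim_A\tau^{-1},\qquad\|B^{-1}\|+\max_jd_j\lesssim_{A,\gamma}\tau^{1-n}.
\end{equation}
\end{proposition}

\begin{proof}
Let $B_0$ be the inverse of the matrix with columns $w_1,\dots,w_n$, so that $\|B_0\|\lesssim_A\tau^{-1}$ and $\|B_0^{-1}\|\lesssim_A1$. Given $\bv$ in the product, let $Y=Y(\bv)$ have columns $B_0v_j-e_j$. For $S\subseteq\{1,\dots,n\}$, let $Y_S$ be the corresponding principal submatrix, with $\det Y_\emptyset:=1$. Applying ii) to the tuple with entries $v_j$ for $j\in S$ and $w_j$ for $j\notin S$, we obtain
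\[
\Big|\sum_{S'\subseteq S}\det Y_{S'}-1\Big|=\big|\det(\mathrm{Id}+Y_S)-1\big|\le\delta.
\]
By inclusion--exclusion, $|\det Y_S|\le2^n\delta$ for every $S\ne\emptyset$. If $\delta$ is small enough, then Lemma~\ref{lem:matrix} b) gives $\mu(Y(\bv))\le\gamma/n$ for all $\bv$.

Now let $M_{ij}:=\sup_{\bv}|Y(\bv)_{ij}|\lesssim_A\tau^{-1}$. The entries along a cycle lie in distinct columns, and the columns of $Y(\bv)$ can be chosen independently. Hence $\mu(M)\le\gamma/n$. Apply Lemma~\ref{lem:matrix} a) to $M$, with $\gamma/n$ in place of $\gamma$, and set $B:=\mathrm{diag}(d_1,\dots,d_n)^{-1}B_0$. The $i$th entry of $d_jBv_j-e_j$ is $Y(\bv)_{ij}d_j/d_i$, which has modulus at most $\gamma/n$. The remaining assertions follow from the definition of $B$ and the bounds for the $d_j$.
\end{proof}

\section{Fourier extension preliminaries}\label{sec:prelim}

\subsection{Lipschitz pieces}
For $1\le j\le n$ and a Lipschitz function $\phi\colon\R^{n-1}\to\R$, define
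\[
\cE_{j,\phi}g(x):=\int_{\R^{n-1}}e^{i(\pi_jx\cdot\xi+x_j\phi(\xi))}g(\xi)\,\ud\xi.
\]
We shall express $E_\Sigma$ in terms of these operators when $\Sigma$ is a polynomial. A set $O$ is \textit{$M$-quasiconvex} if any $a,b\in O$ are joined by a curve in $O$ of length at most $M|a-b|$. We use the following result.

\begin{theorem}[Kurdyka--Parusi\'nski \cite{KP}]\label{thm:KP}
Every semialgebraic set $O\subseteq\R^p\times\R^m$ has a finite partition into semialgebraic sets $O^i$ such that, for some $M$, the fibre $\{\xi:(t,\xi)\in O^i\}$ is $M$-quasiconvex for all $i$ and all $t\in\R^p$.
\end{theorem}

\begin{lemma}\label{lem:pieces}
For each $N$ there is $M=M(n,N)\ge1$ such that the following holds. Let $\Sigma$ be a polynomial map of degree at most $N$, let $b>0$ and $0<\gamma\le1/2$, and let
\[
W:=\{u\in I:|b^{-1}X_\Sigma(u)-e_j|\le\gamma\}.
\]
Then $W$ has a partition into at most $M$ semialgebraic sets $W'$, each associated with an $M\gamma$-Lipschitz function $\phi$, such that for every $f\in L^2(W')$ we have
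\[
E_\Sigma f=\cE_{j,\phi}g\qquad\text{with}\qquad\|g\|_2^2\le2b^{-1}\|f\|_2^2.
\]
Here $g$ vanishes outside the image of $\{f\ne0\}$ under $\pi_j\Sigma$.
\end{lemma}

\begin{proof}
Let the parameter $t$ list $b$, $\gamma$ and the coefficients of $\Sigma$, and write $W_t$, $\Sigma_t$ accordingly. The Jacobian of $\pi_j\Sigma$ is $\pm X_\Sigma\cdot e_j$, which has modulus at least $b/2$ on $W$. So $\pi_j\Sigma$ is a local diffeomorphism near each point of $W$, and the semialgebraic set
\[
G:=\{(t,\xi,u):u\in W_t,\ \pi_j\Sigma_t(u)=\xi\}
\]
has finite fibres over $(t,\xi)$. By cylindrical decomposition \cite[\S2.3]{BCR}, $G$ is a finite disjoint union of graphs of continuous semialgebraic maps $u=h(t,\xi)$. Apply Theorem~\ref{thm:KP} to the domains of these maps, and then fix $t$. This partitions $W$ into sets $W'=h(O)$, where $h$ is a continuous right inverse of $\pi_j\Sigma$ on an $M_0$-quasiconvex set $O$. Both $M_0$ and the number of sets are bounded in terms of $n$ and $N$.

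Put $\phi:=e_j\cdot\Sigma\circ h$ on $O$. Near any $\xi\in O$, continuity forces $h$ to agree on $O$ with a smooth local inverse of $\pi_j\Sigma$. Hence $\phi$ agrees there with a smooth function whose gradient at $\xi$ is $-\pi_jX_\Sigma/(X_\Sigma\cdot e_j)$, evaluated at $h(\xi)$. This gradient has length at most $2\gamma$. Integrating along curves in $O$ shows that $\phi$ is $2M_0\gamma$-Lipschitz, and we extend it to $\R^{n-1}$ with the same constant. Finally, change variables $\xi=\pi_j\Sigma(u)$ on $W'$. This gives the stated formula with $g:=(f/|X_\Sigma\cdot e_j|)\circ h$ on $O$ and $g:=0$ elsewhere, and
\[
\|g\|_2^2=\int_{W'}\frac{|f|^2}{|X_\Sigma\cdot e_j|}\le2b^{-1}\|f\|_2^2.\qedhere
\]
\end{proof}

\subsection{Localisation}
Fix $\lambda$-Lipschitz functions $\phi_1,\dots,\phi_n\colon\R^{n-1}\to\R$. Let $P_j$ be the Fourier multiplier on $\R^n$ with symbol $\xi_j-\phi_j(\pi_j\xi)$. For $r>0$ define
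\[
\|v\|_{j,r}^2:=r^{-1}\|v\|_2^2+r\|P_jv\|_2^2.
\]
Fix also a Schwartz function $\chi$ on $\R$ with $\hat\chi$ supported in $[-1,1]$ and $|\chi|\ge1$ on $[-1,1]$.

\begin{lemma}\label{lem:norms}
Let $0<\rho\le r$ and $\|v\|_{j,r}<\infty$.
\begin{enumerate}[a)]
\item We have $\sup_{x_j}\int_{\R^{n-1}}|v|^2\,\ud(\pi_jx)\lesssim\|v\|_{j,r}^2$. If $\hat v$ is supported where $|\pi_j\xi|_\infty\le3$, then also $\|v\|_\infty\lesssim\|v\|_{j,r}$.
\item For any $a\in\R$, we have $\|\chi((x_j-a)/\rho)\,v\|_{j,\rho}\lesssim\|v\|_{j,r}$.
\item Let $Z\subset\R^{n-1}$ be a finite $\rho$-separated set, and for $z=(z_i)_{i\ne j}\in Z$ let $\psi_{j,z}(x):=\prod_{i\ne j}\chi((x_i-z_i)/\rho)$. Then
\[
\sum_{z\in Z}\|\psi_{j,z}v\|_{j,r}^2\lesssim\big(1+\#Z\,(\lambda r/\rho)^2\big)\|v\|_{j,r}^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
a) Since $\int_\R(r^{-1}+rs^2)^{-1}\,\ud s=\pi$, the Cauchy--Schwarz inequality in $\xi_j$ gives
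\[
\int_{\R^{n-1}}\Big(\int_\R|\hat v|\,\ud\xi_j\Big)^2\ud(\pi_j\xi)\lesssim\|v\|_{j,r}^2.
\]
The first claim follows by Plancherel's theorem. The second follows by applying Cauchy--Schwarz once more, to bound $\|\hat v\|_1$.

b) Write $\chi_a:=\chi((x_j-a)/\rho)$. Then $P_j(\chi_av)=\chi_aP_jv-i(\partial_j\chi_a)v$, so
\[
\|\chi_av\|_{j,\rho}^2\lesssim\rho^{-1}\int\big(|\chi_a|^2+\rho^2|\partial_j\chi_a|^2\big)|v|^2+\rho\|P_jv\|_2^2.
\]
The first term is controlled by a), and the second by $\rho\le r$.

c) Regard $\psi=\psi_{j,z}$ as a function on $\R^{n-1}$. On the Fourier side, the commutator $[P_j,\psi]$ acts in the variable $\pi_j\xi$, with kernel a constant multiple of $\hat\psi(\zeta-\zeta')(\phi_j(\zeta')-\phi_j(\zeta))$. Its norm on $L^2$ is therefore
\[
\lesssim\lambda\int|\zeta||\hat\psi(\zeta)|\,\ud\zeta\lesssim\lambda/\rho.
\]
Since $\sum_z|\psi_{j,z}|^2\lesssim1$, the left-hand side of c) is $\lesssim\|v\|_{j,r}^2+\#Z\,r(\lambda/\rho)^2\|v\|_2^2$, as required.
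\end{proof}

\section{The recursive scheme}\label{sec:recursion}

\subsection{A reformulation}
The analytic part of the argument is the following estimate. Its constant depends on the graphs only through their Lipschitz bound.

\begin{proposition}\label{prop:Lip}
For each $\eta>0$ there is $\lambda=\lambda(n,\eta)>0$ such that the following holds. If $\phi_1,\dots,\phi_n$ are $\lambda$-Lipschitz, $r,L\ge1$ and $g_j\in L^2([-L,L]^{n-1})$, then
\[
\Big\|\prod_{j=1}^n\cE_{j,\phi_j}g_j\Big\|_{L^q(Q_r)}\lesssim_\eta(rL)^\eta\prod_{j=1}^n\|g_j\|_2.
\]
\end{proposition}

To prove this, fix the $\phi_j$ and for $r\ge1$ let $\fA(r)$ be the least constant such that
\[
\int_Q\prod_{j=1}^n|v_j|^q\le\fA(r)\prod_{j=1}^n\|v_j\|_{j,r}^q
\]
for all axis-parallel cubes $Q$ of side $r$ and all $v_j\in L^2(\R^n)$ satisfying
\begin{equation}\label{eq:support}
\operatorname{supp}\hat v_j\subseteq\{\xi:|\pi_j\xi|_\infty\le1+2/r\}.
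\end{equation}
By Lemma~\ref{lem:norms} a), $\fA(r)\lesssim r^n$. In particular, $\fA(1)\lesssim1$.

\subsection{Recursive step}

\begin{lemma}\label{lem:step}
There is $C_0=C_0(n)$ such that, if $K\ge2$ is an integer and $\lambda\le K^{-(n+1)/2}$, then $\fA(r)\le C_0\fA(r/K)$ for all $r\ge K$.
\end{lemma}

Granting this for the moment, we deduce the proposition.

\begin{proof}[Proof (of Proposition~\ref{prop:Lip})]
Choose $K$ with $C_0\le K^{\eta q}$ and set $\lambda:=K^{-(n+1)/2}$. Iterating Lemma~\ref{lem:step} gives $\fA(K^m)\lesssim K^{m\eta q}$.

Replace $\phi_j$ by $L^{-1}\phi_j(L\,\cdot)$, $g_j$ by $L^{n-1}g_j(L\,\cdot)$ and $r$ by $rL$. This preserves the Lipschitz constants and multiplies both sides of the desired inequality by $L^{n(n-1)/2}$. We may thus assume $L=1$. Let $\rho$ be the least power of $K$ with $\rho\ge2r$, and put $v_j:=\chi(x_j/\rho)\cE_{j,\phi_j}g_j$. Then \eqref{eq:support} holds at scale $\rho$, and
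\[
P_jv_j=-i\rho^{-1}\chi'(x_j/\rho)\cE_{j,\phi_j}g_j.
\]
Plancherel's theorem on the hyperplanes $\{x_j=\text{const}\}$ gives $\|v_j\|_{j,\rho}\lesssim\|g_j\|_2$. Since $|v_j|\ge|\cE_{j,\phi_j}g_j|$ on $Q_r$, the bound for $\fA(\rho)$ completes the proof.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:step})]
Let $\rho:=r/K$. Divide $Q$ into $K^n$ cubes $Q(z)$ of side $\rho$ and centre $z$, and put $\chi_z(x):=\prod_{i=1}^n\chi((x_i-z_i)/\rho)$. Then $|\chi_z|\ge1$ on $Q(z)$. The functions $\chi_zv_j$ satisfy \eqref{eq:support} at scale $\rho$, because $1+2/r+1/\rho\le1+2/\rho$. Consequently,
\[
\int_Q\prod_j|v_j|^q\le\sum_z\int_{Q(z)}\prod_j|\chi_zv_j|^q\le\fA(\rho)\sum_z\prod_j\|\chi_zv_j\|_{j,\rho}^q.
\]
We have $\chi_z=\chi((x_j-z_j)/\rho)\psi_{j,\pi_jz}$, so Lemma~\ref{lem:norms} b) yields
\[
\|\chi_zv_j\|_{j,\rho}^2\lesssim a_j(\pi_jz),\qquad\text{where}\quad a_j(z'):=\|\psi_{j,z'}v_j\|_{j,r}^2.
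\]
Since $q/2=1/(n-1)$, the discrete Loomis--Whitney inequality applies and gives
\[
\sum_z\prod_ja_j(\pi_jz)^{1/(n-1)}\le\prod_j\Big(\sum_{z'}a_j(z')\Big)^{1/(n-1)}.
\]
For each $j$ there are $K^{n-1}$ points $z'=\pi_jz$. By Lemma~\ref{lem:norms} c),
\[
\sum_{z'}a_j(z')\lesssim(1+K^{n+1}\lambda^2)\|v_j\|_{j,r}^2\lesssim\|v_j\|_{j,r}^2.
\]
None of the implicit constants depends on $K$, and the lemma follows.
\end{proof}

\subsection{Proof of the main results}
Fix a $0$-transverse system and $\varepsilon>0$. We choose parameters in the following order.
\begin{itemize}
\item Let $\eta:=\varepsilon/(3n^3)$ and $N:=\lceil n^3/\eta\rceil$.
\item Let $\lambda$ be given by Proposition~\ref{prop:Lip}, and $M$ by Lemma~\ref{lem:pieces}.
\item Let $0<\gamma_n\le1/4$ be such that $|\det(\mathrm{Id}+Y)-1|\le1/2$ for all complex $n\times n$ matrices $Y$ with entries of modulus at most $2\gamma_n$. Put $\gamma:=\min\{\gamma_n,\lambda/(2M)\}$.
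\item Let $\delta=\delta(n,\gamma)$ be given by Proposition~\ref{prop:coords}.
\end{itemize}
In this subsection, implicit constants may depend on $\varepsilon$ and on an upper bound for the $C^{N+1}$ norms of the $\Sigma_j$. Put $\tau:=R^{-n(n-1)}$. The pointwise bound $|E_jf_j|\lesssim\|f_j\|_2$ gives
\begin{equation}\label{eq:trivial}
\Big\|\prod_jE_jf_j\Big\|_{L^q(Q_R)}\lesssim\tau^{-1/2}\prod_j\|f_j\|_2,
\end{equation}
and the same holds for $T$. Since $\Delta\lesssim1$, we may therefore assume in both theorems that $R$ is large.

Apply Proposition~\ref{prop:freeze} to $V_j:=X_j(U_j)$ and pull the partitions back to the $U_j$. This divides $U_1\times\dots\times U_n$ into $O((\log R)^{n2^{n-1}})$ \textit{cells} $U_1'\times\dots\times U_n'$. Call a cell \textit{small} if alternative i) holds, and \textit{regular} otherwise. For a regular cell, write $\Delta_0:=\det\bw$. This is a value taken by $\Delta$ on the cell.

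\begin{lemma}\label{lem:cell}
If $U_1'\times\dots\times U_n'$ is a regular cell and $f_j\in L^2(U_j')$, then
\[
\Big\|\prod_{j=1}^nE_jf_j\Big\|_{L^q(Q_R)}\lesssim R^{2\varepsilon/3}\Delta_0^{-1/2}\prod_{j=1}^n\|f_j\|_2.
\]
\end{lemma}

\begin{proof}
Divide $I$ into $O(R^{\eta(n-1)})$ cubes of side at most $R^{-\eta}$. By \eqref{eq:triangle}, at the cost of a factor $O(R^{\eta n^3})=O(R^{\varepsilon/3})$ we may assume that each $f_j$ vanishes outside one such cube $I_j$. Let $\tilde\Sigma_j$ be the Taylor polynomial of $\Sigma_j$ of degree $N$ at the centre of $I_j$. Then
\[
\|\Sigma_j-\tilde\Sigma_j\|_{C^1(I_j)}\lesssim R^{-\eta N}\le R^{-n^3}.
\]
On $Q_R$, the products $\prod_jE_jf_j$ and $\prod_jE_{\tilde\Sigma_j}f_j$ differ pointwise by $O(R^{1-n^3})\prod_j\|f_j\|_2$. The difference has $L^q(Q_R)$ norm $O(1)\prod_j\|f_j\|_2$, which is acceptable because $\Delta_0\lesssim1$. It therefore suffices to treat the $\tilde\Sigma_j$.

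Let $B$ and $d_j$ be given by Proposition~\ref{prop:coords}, and define
\[
\Sigma_j^*:=B^{-\top}\tilde\Sigma_j,\qquad b_j:=(d_j\det B)^{-1}.
\]
By \eqref{eq:affine}, $E_{\tilde\Sigma_j}f_j(x)=E_{\Sigma_j^*}f_j(Bx)$ and $b_j^{-1}X_{\Sigma_j^*}=d_jBX_{\tilde\Sigma_j}$. By \eqref{eq:size}, $d_j\|B\|\lesssim\tau^{-n}=R^{n^3-n^2}$. Hence \eqref{eq:coords} gives, for large $R$,
\[
|b_j^{-1}X_{\Sigma_j^*}-e_j|\le\gamma+O(R^{-n^2})\le2\gamma\qquad\text{on }U_j'\cap I_j.
\]
Lemma~\ref{lem:pieces} now writes $E_{\Sigma_j^*}f_j$ as a sum of at most $M$ terms $\cE_{j,\phi}g$. In each term $\phi$ is $\lambda$-Lipschitz, $\|g\|_2\lesssim b_j^{-1/2}\|f_j\|_2$, and $g$ vanishes outside $[-L,L]^{n-1}$ for some $1\le L\lesssim\tau^{1-n}$. Also, $BQ_R\subseteq Q_r$ for some $1\le r\lesssim R\tau^{-1}$. Thus $rL\lesssim R^{n^3}$, and Proposition~\ref{prop:Lip} yields
\begin{align*}
\Big\|\prod_jE_{\tilde\Sigma_j}f_j\Big\|_{L^q(Q_R)}
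&=(\det B)^{-(n-1)/2}\Big\|\prod_jE_{\Sigma_j^*}f_j\Big\|_{L^q(BQ_R)}\\
&\lesssim R^{\varepsilon/3}(\det B)^{-(n-1)/2}\prod_jb_j^{-1/2}\|f_j\|_2.
\end{align*}
Finally, \eqref{eq:coords} shows that $\prod_jb_j^{-1}=(\det B)^{n-1}\Delta_0^{-1}$, so the powers of $\det B$ cancel.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
If $\nu\le\tau$, then \eqref{eq:trivial} suffices. Otherwise every non-empty cell is regular, with $\Delta_0\ge\nu$. Sum the bound of Lemma~\ref{lem:cell} over the cells using \eqref{eq:triangle}. The resulting power of $\log R$ is $O(R^{\varepsilon/3})$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:weighted})]
As before, it is enough to treat a single cell, with a loss of $R^{2\varepsilon/3}$. On a small cell, $|T(f_1,\dots,f_n)|\lesssim\tau^{1/2}\prod_j\|f_j\|_2$ pointwise, and $|Q_R|^{1/q}\lesssim\tau^{-1/2}$.

On a regular cell, let $Y(\bu)$ be the matrix with columns $d_jBX_j(u_j)-e_j$. By \eqref{eq:coords}, its entries have modulus at most $\gamma_n$, and $\Delta(\bu)=\Delta_0\det(\mathrm{Id}+Y(\bu))$. By the choice of $\gamma_n$ and Cauchy's estimates, we have an expansion in the $n^2$ entries of $Y$,
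\[
\det(\mathrm{Id}+Y)^{1/2}=\sum_\alpha c_\alpha Y^\alpha,\qquad|c_\alpha|\lesssim(2\gamma_n)^{-|\alpha|}.
\]
The $j$th column of $Y(\bu)$ depends only on $u_j$. So $Y(\bu)^\alpha=\prod_jm_{j,\alpha}(u_j)$, where $\prod_j\sup_{U_j'}|m_{j,\alpha}|\le\gamma_n^{|\alpha|}$, and
\[
T(f_1,\dots,f_n)=\Delta_0^{1/2}\sum_\alpha c_\alpha\prod_jE_j(m_{j,\alpha}f_j).
\]
By Lemma~\ref{lem:cell}, the term indexed by $\alpha$, including the factor $\Delta_0^{1/2}$, has $L^q(Q_R)$ norm $O(2^{-|\alpha|}R^{2\varepsilon/3})\prod_j\|f_j\|_2$. These bounds are summable by \eqref{eq:triangle}.
\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor:poly})]
We may assume $\Sigma_j(0)=0$ and replace $\Omega$ by the convex hull of $\Omega\cup(-\Omega)$. By \eqref{eq:affine}, both estimates are invariant under linear changes of variable with positive determinant. John's theorem thus allows us to assume
\[
\{|x|\le R/\sqrt n\}\subseteq\Omega\subseteq Q_R.
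\]
Then $|\Sigma_j|\le\sqrt n$ on $I$. Since the degrees are at most $d$, all derivatives of the $\Sigma_j$ are bounded on $I$ in terms of $n$ and $d$, and the two theorems apply.
\end{proof}

\appendix

\section{Examples}

\begin{proof}[Proof (of Proposition~\ref{prop:examples})]
a) Here constants may depend on the $C^2$ norms of the $\Sigma_j$. Put $y_i:=X_i(u_i)$ and, for a small constant $c>0$,
\begin{align*}
P&:=\Big\{\sum_it_iy_i:|t_i|\le cR\Big\}\subseteq Q_R,\\
F_j&:=\big\{u:|y_i\cdot D\Sigma_j(u_j)(u-u_j)|\le R^{-1}\text{ for all }i\ne j\big\}.
\end{align*}
By the Cauchy--Binet formula, the matrix $(y_i\cdot\partial_a\Sigma_j(u_j))_{i\ne j,\,a}$ has determinant $\pm\nu_0$. Hence
\[
|P|=(2cR)^n\nu_0,\qquad|F_j|=(2/R)^{n-1}\nu_0^{-1},\qquad\operatorname{diam}F_j\lesssim(R\nu_0)^{-1}.
\]
In particular, $F_j\subseteq U_j$ for large $R$. Since $y_j$ is orthogonal to the range of $D\Sigma_j(u_j)$, for $x\in P$ and $u\in F_j$ we have
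\[
|x\cdot(\Sigma_j(u)-\Sigma_j(u_j))|\le nc+O(R^{-1}\nu_0^{-2})\le1
\]
once $R$ is large. Taking $f_j:=\mathbf 1_{F_j}$, we get $|E_jf_j|\ge|F_j|/2$ on $P$. Therefore
\[
\frac{\|\prod_jE_jf_j\|_{L^q(Q_R)}}{\prod_j\|f_j\|_2}\gtrsim|P|^{(n-1)/2}\prod_j|F_j|^{1/2}\gtrsim\nu_0^{-1/2}.
\]

b) Let $\omega_1,\dots,\omega_n\in\R^{n-1}$ be the vertices of a regular simplex inscribed in the unit sphere, so that $\sum_j\omega_j=0$. Let $L_j\colon\R^{n-2}\to\omega_j^\perp$ be linear isometries, and define
\[
\Sigma_j(w,s):=\big(L_jw+\tfrac12s^2\omega_j,\ s\big),\qquad(w,s)\in\R^{n-2}\times\R.
\]
Then $X_j=\pm(\omega_j,-s)$. Summing the columns $(\omega_j,-s_j)$ shows that $|\Delta|=c_1|s_1+\dots+s_n|$ for some $c_1>0$. Note that $s_1+\dots+s_n$ is the last coordinate of $\sum_j\Sigma_j(u_j)$.

Choose smooth $f_j\ge0$, supported in the interior of $I$, with $f_j(0)>0$. The map $\bu\mapsto\sum_j\Sigma_j(u_j)$ is a submersion, since $X_1$ and $X_2$ are never parallel. It therefore pushes $\prod_jf_j(u_j)\,\ud\bu$ forward to $G(\xi)\,\ud\xi$, where $G\in C_c^\infty(\R^n)$, $G\ge0$ and $G(0)>0$. Writing $x=(x',x_n)$, we obtain
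\[
T(f_1,\dots,f_n)(x)=c_1^{1/2}\int_\R e^{ix_ns}|s|^{1/2}g(x',s)\,\ud s,\qquad g(x',s):=\int_{\R^{n-1}}e^{ix'\cdot\xi'}G(\xi',s)\,\ud\xi'.
\]
For $x'$ in a small fixed ball about the origin, $|g(x',0)|$ is bounded below. Uniformly on this ball, the integral in $s$ equals
\[
-\sqrt{\pi/2}\,g(x',0)|x_n|^{-3/2}+O(|x_n|^{-5/2})\qquad\text{as }|x_n|\to\infty.
\]
For $n\ge5$ and large $R$, it follows that $\int_{Q_R}|T(f_1,\dots,f_n)|^q\ge cR^{1-3/(n-1)}$. Raising this to the power $1/q=(n-1)/2$ gives the claim.
\end{proof}

\end{document}
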